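\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\e}{{\varepsilon}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\pf}{\noindent\underline{Proof.}\ }

\title{Inverse problems at a fixed energy for Schr\"odinger equations with
Yang-Mills potentials and unknown obstacles.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Schr\"odinger equation with smooth $m\times m$ Yang-Mills
potentials, not necessarily Hermitian, in a bounded domain of $\R^n$, $n\geq2$,
with finitely many obstacles of arbitrary shape. We show that the
Dirichlet-to-Neumann operator at a single energy, restricted to any open piece
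of the outer boundary, determines the obstacles, and determines the potentials
up to a gauge transformation.
\end{abstract}

\section{Introduction.}

Let $\Omega_0\subset\R^n$, $n\geq2$, be a bounded domain with smooth boundary.
The obstacles $\Omega_1,\dots,\Omega_r$, $r\geq0$, are smooth domains whose
closures are disjoint and lie in $\Omega_0$, and
$\Omega=\Omega_0\setminus\bigcup_j\overline{\Omega_j}$ is supposed to be
connected. For a fixed $k\in\C$ we study the boundary value problem
\begin{equation}\label{1.1}
\sum_{j=1}^n\Big(-i\frac{\partial}{\partial x_j}+A_j(x)\Big)^2u+V(x)u-k^2u=0
\quad\mbox{in }\Omega,
\end{equation}
\begin{equation}\label{1.2}
u|_{\partial\Omega_0}=f,\qquad u|_{\partial\Omega_j}=0,\quad 1\leq j\leq r.
\end{equation}
Here $u$ takes values in $\C^m$, and $A_j,V\in C^\infty(\overline\Omega)$ are
arbitrary complex $m\times m$ matrices. The only condition on $k$ is that
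(\ref{1.1}), (\ref{1.2}) be uniquely solvable. Given a nonempty open set
$\Gamma\subset\partial\Omega_0$, the local Dirichlet-to-Neumann (D-to-N)
operator is
\[
\Lambda_\Gamma f=\Big(\frac{\partial u}{\partial\nu}+i(A\cdot\nu)u\Big)\Big|_\Gamma,
\qquad f\in C_0^\infty(\Gamma),
\]
where $\nu$ is the exterior unit normal. Write $G(\Omega)$ for
$C^\infty(\overline\Omega,GL(m,\C))$. Two sets of potentials are gauge
equivalent if, for some $g\in G(\Omega)$,
\begin{equation}\label{1.3}
A^{(2)}=g^{-1}A^{(1)}g-ig^{-1}\frac{\partial g}{\partial x},\qquad
V^{(2)}=g^{-1}V^{(1)}g .
\end{equation}
Our result is the following.

\begin{theorem}\label{T1}
Let $\Omega^{(1)},\Omega^{(2)}$ be obtained from $\Omega_0$ by removing two
families of obstacles. Let $\Lambda^{(p)}_\Gamma$, $p=1,2$, be the local D-to-N
operators of potentials $(A^{(p)},V^{(p)})$ in $\Omega^{(p)}$. Suppose that
$\Lambda^{(2)}_\Gamma=g_0^{-1}\Lambda^{(1)}_\Gamma g_0$ for one value of $k$ and
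some $g_0\in G(\Omega^{(1)})$. Then $\Omega^{(1)}=\Omega^{(2)}$, and
(\ref{1.3}) holds with a gauge $g\in G(\Omega^{(1)})$ equal to $g_0$ on $\Gamma$.
\end{theorem}

Transforming $(A^{(1)},V^{(1)})$ by $g_0$, we may and shall take $g_0=I_m$.

Eskin [E1, Theorem 1.1] obtained the gauge equivalence when the obstacles are
known, $\Gamma=\partial\Omega_0$, $\Omega_0$ is diffeomorphic to a ball, and the
data are given for an interval of values of $k$. Theorem \ref{T1} removes these
four assumptions. His proof passes through the wave equation, as does the
treatment of local data in [KOP], and this is not possible with a single $k$.

At a fixed energy, uniqueness for systems is known when the whole of
$\partial\Omega$, including the surfaces of any obstacles, is accessible: see
[E], [C2] for $n\geq3$ and [AGTU] for $n=2$. In a known plane domain, partial
data for systems were treated by Imanuvilov and Yamamoto [IY]. An unknown plane
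obstacle in an unknown scalar potential is studied in [LLO]. For $n\geq3$,
partial data results long required conditions on the geometry, as in [KSU],
[DKSU], [I], or on the coefficients, such as the Yang-Mills equations in [C1].

The closest results are in three recent preprints, all for $n\geq3$. OpenAI [O1]
recovers a smooth Riemannian metric from zero energy data on an arbitrary
$\Gamma$. The sequel [O2] recovers the metric together with a unitary connection
of rank two; in our notation $m=2$, $A_j^*=A_j$, $V=0$, $k=0$. Chen, Jiang, Liu
and Tao [CJLT] recover a real scalar $V$ on a known manifold, with $A=0$, from
data on the whole boundary. These papers allow curved metrics, which we do not
consider. For the Euclidean equation (\ref{1.1}), Theorem \ref{T1} goes beyond
them: $m$ and $k$ are arbitrary, $A$, $V$ and the obstacles are all unknown, and
no self-adjointness is assumed.

The proof has a local and a global step. In \S2 we pass from $\Lambda_\Gamma$ to
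Green's functions, as in [LaU], and state a theorem on the local continuation of
a gauge. In \S3 we deduce Theorem \ref{T1} from it. In \S4 we construct an
operator $T$ that carries solutions of the second equation to solutions of the
first. The scheme of \S\S2--4 is that of [O1], [O2], [CJLT], where one finds the
exterior sources, the touching ball, and the mixed Green's function whose flux
defines $T$. The doubly orthogonal expansion used there goes back to work on
separately harmonic functions [Z]. We use no theorem from these preprints.

The new part is \S\S5--6. We apply $T$ to special solutions, similar to the
formal powers of Bers [B]. The resulting moments satisfy an infinite system in
which only consecutive moments are coupled and the potentials enter only through
lower order terms. We then prove unique continuation for this system. The
estimate behind it compares operators that raise and lower the degree of
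spherical harmonics. This device comes from tensor tomography (cf.\ [PS]) and is
also used in [O1].

Theorem \ref{T1} applies to the Aharonov-Bohm effect [AB], [WY]. The phase
factor of a path $\gamma$ in $\overline\Omega$ is the final value of the solution
of $i\dot c=(\dot\gamma\cdot A)c$, $c(0)=I_m$. If both ends of $\gamma$ lie on
$\Gamma$, a gauge equal to $I_m$ on $\Gamma$ does not change it. Thus
measurements at one energy on an arbitrarily small $\Gamma$ determine the
non-abelian phase factors around all the obstacles.

\section{Reduction to Green's functions.}

We work with operators
\begin{equation}\label{2.1}
L=\Delta+b(x)\cdot\nabla+c(x)
\end{equation}
having smooth matrix coefficients. The negative of the operator in (\ref{1.1})
has this form, with $b=2iA$. We call it $L_p$ for the $p$-th set of potentials.
Since $L_p$ determines $A^{(p)}$ and $V^{(p)}$, (\ref{1.3}) is equivalent to the
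operator identity $L_1g=gL_2$. The transposed operator
$L^tv=\Delta v-\sum\partial_j(vb_j)+vc$ acts on rows. Both $L$ and $L^t$ have the
unique continuation property [Ar]: a solution in a connected open set is zero if
it vanishes on a nonempty open subset, or if it has zero Cauchy data on an open
piece of a smooth boundary.

A \emph{Green's function} of $L$ in an open set $U$ is the kernel $G(x,y)$ of a
continuous operator $\cG:C_0^\infty(U)\to C^\infty(U)$ with
$L\cG\varphi=\cG L\varphi=\varphi$. Off the diagonal $L_xG=L^t_yG=0$, so $G$ is
smooth there. Identities between Green's functions are understood off the
diagonal. The next theorem is proved in \S\S4--6.

\begin{theorem}\label{T2}
Let $L_1,L_2$ be operators of the form (\ref{2.1}) with Green's functions
$G_1,G_2$ in a neighborhood $U$ of $x^0$. Let $B$ be an open ball with
$x^0\in\partial B$, and let $W=U\cap B$. Suppose $L_1=L_2$ in $W$ and $G_1=G_2$
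in $W\times W$. Then in some ball $U'$ centered at $x^0$ there is a smooth
nonsingular matrix $g$ such that $L_1g=gL_2$ in $U'$ and $g=I_m$ in $U'\cap W$.
\end{theorem}

We first produce a region where the Green's functions agree. Near
$\partial\Omega_0$ use coordinates $(x',s)$, where $x'\in\partial\Omega_0$ and
$s$ is the distance along the inner normal. Solve
$\partial_sg_p=-iA^{(p)}_sg_p$, $g_p|_{s=0}=I_m$, where $A_s^{(p)}$ is the normal
component. Extend $g_p$ to $\Omega^{(p)}$ as $g_p(x',s\chi(s))$, with a cutoff
$\chi$ equal to $1$ near $0$. These gauges do not change $\Lambda^{(p)}_\Gamma$.
So we may assume that $A^{(p)}_s=0$ near $\partial\Omega_0$.

\begin{lemma}\label{L2.1}
The coefficients of $L_1-L_2$ vanish to infinite order on $\Gamma$.
\end{lemma}

\pf We have $L_p=\partial_s^2+\kappa\partial_s-Q_p$, where $\kappa$ is scalar and
$Q_p$ is tangential. In a chart on $\Gamma$ the symbol of $Q_1-Q_2$ has the form
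$q=\alpha(x',s)\cdot\xi'+\beta(x',s)$. We use the factorization of Lee and
Uhlmann [LeU], which needs only that the principal part be scalar (cf.\ [C1]).
It gives classical pseudodifferential operators $B_p(s)$ in $x'$, smooth in $s$,
with principal symbol $-|\xi'|_sI_m$, such that, modulo smoothing operators,
\[
\partial_sB_p+B_p^2+\kappa B_p=Q_p,\qquad B_p(0)=-\Lambda^{(p)}_\Gamma\ \mbox{ on }\Gamma .
\]
Thus $D=B_1-B_2$ has order $0$, its symbol vanishes at $s=0$, and
$\partial_sD+B_1D+DB_2+\kappa D=Q_1-Q_2$.

Expand all symbols in powers of $s$ and in homogeneous functions of $\xi'$. Give
the weight $j+l$ to $s^j$ times a function homogeneous of degree $-l$. Suppose
the expansion of $q$ is not zero. Then neither is that of the symbol of $D$; let
$d_w$ be its part of lowest weight $w\geq0$. It is a nonzero polynomial in $s$.
The terms of weight $w-1$ in the equation give
\[
(\partial_s-2|\xi'|_0)d_w=s^w\alpha_w(x')\cdot\xi'+s^{w-1}\beta_{w-1}(x'),
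\]
where $\alpha_w,\beta_{w-1}$ are Taylor coefficients and $\beta_{-1}=0$. Multiply
by $e^{-2s|\xi'|_0}$ and integrate over $s>0$. The left side gives
$-d_w|_{s=0}=0$. The odd and even parts in $\xi'$ of the right side then give
$\alpha_w=0$ and $\beta_{w-1}=0$. Hence $d_w=0$, a contradiction. \qed

\medskip
Take $0\leq\vartheta\in C_0^\infty(\Gamma)$ with $\{\vartheta>0\}$ nonempty and
connected, and put
\[
\tilde\Omega_p=\Omega^{(p)}\cup\{-\vartheta(x')<s\leq0\},\qquad
W_0=\{-\vartheta(x')<s<0\}.
\]
By Lemma \ref{L2.1} the potentials have smooth extensions to the closures of
$\tilde\Omega_p$ that agree in $W_0$. We multiply $\vartheta$ by a small
constant. Then $\tilde\Omega_p$ is the image of $\Omega^{(p)}$ under a
diffeomorphism $C^2$-close to the identity, so
$L_p:H^2\cap H^1_0\to L^2$ is invertible in $\tilde\Omega_p$ too. Let $\cG_p$ be
the inverse and $G_p$ its kernel.

\begin{lemma}\label{L2.2}
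$\cG_1F=\cG_2F$ in $W_0$ for all $F\in C_0^\infty(W_0)$.
\end{lemma}

\pf The trace $f$ of $\cG_1F$ on $\partial\Omega_0$ belongs to
$C_0^\infty(\Gamma)$. Let $u$ equal $\cG_1F$ in $W_0$, and let it equal the
solution of the second problem (\ref{1.1}), (\ref{1.2}) in $\Omega^{(2)}$. Since
$\Lambda_\Gamma^{(1)}f=\Lambda_\Gamma^{(2)}f$, the two pieces have the same
Cauchy data on the interface. So $u\in H^2\cap H_0^1(\tilde\Omega_2)$ and
$L_2u=F$, that is, $u=\cG_2F$. \qed

\section{Global gauge equivalence and the obstacles.}

We now derive Theorem \ref{T1} from Theorem \ref{T2}. Fix a ball
$W_1\Subset W_0$ and write $u_p^F=\cG_pF$ for $F\in C_0^\infty(W_1)$.

\begin{lemma}\label{L3.1}
For each $x\in\tilde\Omega_p$ the vectors $u_p^F(x)$ fill $\C^m$.
\end{lemma}

\pf Let a row $\eta$ annihilate all of them. The distribution
$v:F\mapsto\eta\,(\cG_pF)(x)$ in $\tilde\Omega_p$ satisfies
$L_p^tv=\eta\delta_x$ and vanishes in $W_1$. By unique continuation it is
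supported at $x$. If $v\neq0$, then $L^t_pv$ has order at least two. Hence $v=0$
and $\eta=0$. \qed

\medskip
Call a connected open set $O$ with
$W_0\subset O\subset\tilde\Omega_1\cap\tilde\Omega_2$ \emph{good} if it carries a
smooth nonsingular $g$ such that $L_1g=gL_2$ in $O$ and $g=I_m$ in $W_0$. The set
$W_0$ is good. In a good set $u_1^F-gu_2^F$ solves $L_1u=0$, and it vanishes in
$W_0$ by Lemma \ref{L2.2}. Therefore
\begin{equation}\label{3.1}
u_1^F=gu_2^F\quad\mbox{in }O.
\end{equation}
By Lemma \ref{L3.1} this determines $g(x)$ independently of $O$. So the union of
all good sets is good, and from now on $O$ denotes this union. We have
\begin{equation}\label{3.2}
G_1(x,y)=g(x)G_2(x,y)g^{-1}(y)\quad\mbox{in }O\times O,
\end{equation}
since both sides solve $L_1^tv=0$ in $y\in O\setminus\{x\}$ and agree for
$y\in W_1$ by (\ref{3.1}). Also, (\ref{1.3}) gives
\begin{equation}\label{3.3}
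\nabla g=i(gA^{(2)}-A^{(1)}g),\qquad \nabla g^{-1}=i(g^{-1}A^{(1)}-A^{(2)}g^{-1}).
\end{equation}
Hence $g$, $g^{-1}$ and each of their derivatives are bounded on every set whose
points are joined to a fixed point by paths in $O$ of bounded length.

We claim that $\partial O$ does not meet $\tilde\Omega_1\cap\tilde\Omega_2$.
Otherwise take a point of $O$ close to such a boundary point, and the largest
ball $B\subset O$ centered there. Then $\partial B$ contains a point
$x^0\in\partial O\cap\tilde\Omega_1\cap\tilde\Omega_2$. By (\ref{3.3}), $g|_B$ has
a smooth nonsingular extension $\tilde g$ to a neighborhood of $\overline B$. By
(\ref{3.2}), Theorem \ref{T2} applies to $L_1$ and $\tilde gL_2\tilde g^{-1}$.
Multiplying the resulting gauge by $\tilde g$, we get a nonsingular $g'$ in a
ball $U'\ni x^0$ disjoint from $W_1$, with $L_1g'=g'L_2$ in $U'$ and $g'=g$ in
$U'\cap B$. Unique continuation gives $u_1^F=g'u_2^F$ in $U'$. By (\ref{3.1}) and
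Lemma \ref{L3.1}, $g'=g$ on all of $U'\cap O$. Thus $O\cup U'$ is good, although
$x^0\notin O$. This proves the claim.

Suppose next that $O\neq\tilde\Omega_2$. Join $W_0$ to a point outside $O$ by a
polygonal path in $\tilde\Omega_2$, and let $x^0$ be its first point outside $O$.
By the claim $x^0\in\partial\tilde\Omega_1$, so $u_1^F(x^0)=0$. Since $g^{-1}$ is
bounded along the path, (\ref{3.1}) gives $u_2^F(x^0)=0$ for all $F$, contrary to
Lemma \ref{L3.1}. Hence $O=\tilde\Omega_2$, and in the same way
$O=\tilde\Omega_1$. It follows that $\Omega^{(1)}=\Omega^{(2)}$, and
$g\in G(\Omega^{(1)})$ by (\ref{3.3}).

Finally, let $u_1,u_2$ solve the two problems (\ref{1.1}), (\ref{1.2}) with the
same $f\in C_0^\infty(\Gamma)$. Then $u_1-gu_2$ solves $L_1u=0$ and has zero
Cauchy data on $\{\vartheta>0\}$, so it vanishes. Thus $f=gf$ for every $f$, and
$g=I_m$ on $\Gamma$. This proves Theorem \ref{T1}. \qed

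\medskip
\noindent\underline{Remark 3.1.} We used the common outer boundary only near
$\Gamma$. So Theorem \ref{T1} holds for any two bounded connected smooth domains
that coincide near a common open piece $\Gamma$ of their boundaries, with zero
Dirichlet data outside $\Gamma$.

\section{Transfer of solutions.}

We start the proof of Theorem \ref{T2} with a normalization. Rigid motions and
dilations preserve its statement. If $B$ is the unit ball, the Kelvin transform
$\mathcal Ku=|x|^{2-n}u(x/|x|^2)$ replaces $L_p$ by
$|x|^{-4}\mathcal KL_p\mathcal K$, which again has the form (\ref{2.1}), and
$\cG_p$ by $\mathcal K\cG_p\mathcal K|x|^4$. It preserves gauge equivalence and
exchanges the two sides of $\partial B$ (cf.\ [DKSU1]). We then dilate, to make
$b$ and $c$ small, and cut them off. So we may assume the following.
\begin{itemize}
\item $x^0=0$, $U=\{|x|<1/2\}$ and $W=U\setminus\mathcal B$, where
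$\mathcal B\subset\{x_n\geq0\}$ is a closed ball of radius at least $1$ with
$0\in\partial\mathcal B$. In particular $W$ contains $U^-=U\cap\{x_n<0\}$.
\item $L_p=\Delta+P_p$ in $\R^n$, where the coefficients of $P_p$ are supported
in $|x|<1$ and have $C^2$-norms below a small constant $\delta_0(n,m)$.
\end{itemize}

We need a classical weighted estimate. Put
$\|u\|_\tau^2=\int|y|^{-2\tau-n}|u|^2dy$. Let $X_\tau$ be the space of functions
in $\R^n\setminus\{0\}$ with $\|u\|_\tau+\|\Delta u\|_{\tau-2}<\infty$. Write
$|y|=e^s$, expand $|y|^{-\tau}u$ in spherical harmonics, and take the Fourier
transform in $s$. On harmonics of degree $l$ the operator $|y|^2\Delta$ becomes
multiplication by $(\tau+i\sigma-l)(\tau+i\sigma+l+n-2)$. If $\tau\in\Z+\frac12$,
both factors have modulus at least $\frac12$, and one has modulus at least
$c(n)(|\tau|+|\sigma|+l)$. So for such $\tau$ the Laplacian maps $X_\tau$
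bijectively onto $\{\|F\|_{\tau-2}<\infty\}$, and for $u\in X_\tau$
\begin{equation}\label{4.1}
|\tau|\,\|u\|_\tau+\|\nabla u\|_{\tau-1}\leq C(n)\|\Delta u\|_{\tau-2},\qquad
\|\nabla^2u\|_{\tau-2}<\infty .
\end{equation}
Let $y=x-a$ with $a\in U$, and let $L$ be one of $L_p,L_p^t$. Since $\delta_0$ is
small, (\ref{4.1}) gives
\begin{equation}\label{4.2}
\|u\|_\tau\leq C\|Lu\|_{\tau-2},\qquad u\in X_\tau,\quad \tau\in\Z+\tfrac12 ,
\end{equation}
with $C$ independent of $\tau$ and $a$.

Fix numbers $\sigma_j\to+\infty$. We say that a sequence of functions $u_j$ has
\emph{type $\leq\mu$} at a point if, for every $\eta>0$, an estimate
$|u_j|\leq C_\eta e^{(\mu+\eta)\sigma_j}$ holds in a neighborhood of the point
independent of $j$. We use the three spheres theorem in the following form.

\begin{lemma}\label{L4.1}
Let $Lu_j=0$ near the shell $r_1\leq|x-a|\leq r_2$, $r_1>0$, and let
$\mu(r)=\mu_0+\kappa\log r$. If $u_j$ has type $\leq\mu(|x-a|)$ on the two
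boundary spheres, then this is so throughout the shell.
\end{lemma}

\pf Apply (\ref{4.2}) to $\chi u_j$, with $|\tau-\kappa\sigma_j|\leq1$. Here
$\chi=1$ on the shell and $\nabla\chi$ is supported close to its boundary.
Interior estimates bound $\nabla u_j$ there. Given $\eta>0$, a suitable $\chi$
shows that the $L^2$-norm of $e^{-\sigma_j\mu(|x-a|)}u_j$ over the shell is
$O(e^{\eta\sigma_j})$. Interior estimates turn this into the pointwise
statement. \qed

\medskip
Let $d>0$ be small and let $\Sigma$ be the plane $x_n=-3d$. For $a\in\Sigma$,
$|a|<1/4$, and $0<\eta<1/10$ put
\begin{gather*}
O_a^+=\{(x,y):\ (1+\eta)|x-a|<|y-a|,\ \ d<|y-a|<20d\},\\
O_a^-=\{(x,y):\ (y,x)\in O_a^+\}.
\end{gather*}

\begin{lemma}\label{L4.2}
If $d$ is small enough, depending on $\eta$, then in each $O_a^\pm$ there is a
smooth matrix $K=K_a^\pm$ such that
\begin{equation}\label{4.3}
L_{1,x}K=L_{2,y}^tK=0,\qquad K=G_1\ \mbox{ if }y\in U^-,\qquad K=G_2\ \mbox{ if }x\in U^- .
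\end{equation}
\end{lemma}

\pf It is enough to treat $O_a^+$. The other case follows on replacing $L_1,L_2$
by $L_2^t,L_1^t$ and exchanging $x$ and $y$. Write $B_r=\{|x-a|<rd\}$. We shall
choose an integer $J$ and a number $R>20$ depending only on $\eta$. Then $d$ is
taken so small that $B_{4^{J+1}R}\subset U$.

Consider the Hilbert space of solutions of $L_1u=0$ in $L^2(B_R)$. Restriction to
$L^2(B_{1/2})$ is injective and factors through every Sobolev space
$H^N(B_{1/2})$. Hence this space has an orthonormal basis $\phi_j$ that is also
orthogonal in $L^2(B_{1/2})$, and the norms $s_j=\|\phi_j\|_{L^2(B_{1/2})}>0$
decay faster than any power of $j$. The rows
\[
c_j(y)=s_j^{-2}\int_{B_{1/2}}\phi_j(x)^*G_2(x,y)\,dx,\qquad y\in U\setminus\overline{B_{1/2}},
\]
solve $L_2^tc_j=0$. If $y\in U^-\setminus\overline{B_R}$, we may replace $G_2$ by
$G_1$ in the integral. Then the $c_j(y)$ are the coefficients of $G_1(\cdot,y)$
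in the basis $\phi_j$. Therefore, with $\sigma_j=-\log s_j$,
\begin{itemize}
\item $\phi_j$ has type $\leq0$ in $B_R$ and type $\leq-1$ in $B_{1/2}$;
\item $c_j$ has type $\leq1$ in $U\setminus\overline{B_{1/2}}$ and type $\leq0$ in
$U^-\setminus\overline{B_R}$.
\end{itemize}

Let $\mu(r)\in[0,1]$ be the least nonnegative bound for the type of $c_j$ on
$\partial B_r$. For $4R\leq r\leq4^JR$ we claim that
\begin{equation}\label{4.4}
\mu(r)\leq\gamma\bar\mu,\qquad\mbox{where }\ 
\bar\mu=\sup_{r/2\leq r'\leq2r}\mu(r'),\quad\gamma=1-2^{-26}.
\end{equation}
Let $z\in\partial B_r$ and $0\leq\theta\leq1$. If the type is $\leq\theta\bar\mu$
for $|y-z|\leq rd/8$, then Lemma \ref{L4.1}, with outer radius $rd/2$, shows that
it is $\leq\frac12(1+\theta)\bar\mu$ for $|y-z|\leq rd/4$. At the lowest point of
$\partial B_r$ we can take $\theta=0$. Any other point of $\partial B_r$ is
reached from it in $26$ steps of length at most $rd/8$. This proves (\ref{4.4}).
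By iteration, $\mu(R')\leq\gamma^J$ for $R'=2^{J+1}R$.

Now let $(x,y)\in O_a^+$, $|x-a|=rd$, $|y-a|=r'd$. By Lemma \ref{L4.1} the types
of $\phi_j$ at $x$ and of $c_j$ at $y$ are at most
\[
-1+\frac{\log_+2r}{\log2R}\qquad\mbox{and}\qquad
1-(1-\gamma^J)\frac{\log2r'}{\log2R'} .
\]
In $O_a^+$ we have $\log_+2r\leq\theta_0\log2r'$, where
$\theta_0=1-\log(1+\eta)/\log40<1$. Choose first $J$ and then $R$ so that
$(1-\gamma^J)\log2R>\theta_0\log2R'$. Then the sum of the two bounds is negative.
Since $\sum s_j^\alpha<\infty$ for all $\alpha>0$, the series
$K=\sum\phi_j(x)c_j(y)$ converges locally uniformly in $O_a^+$. Its sum solves
both equations in (\ref{4.3}), and so is smooth.

Let $\varphi\in L^2(B_{1/2})$ be orthogonal to all $\phi_j$. Then
$\int\varphi(x)^*G_2(x,y)dx$ vanishes for $y\in U^-\setminus\overline{B_R}$, and
hence in $U\setminus\overline{B_{1/2}}$ by unique continuation. So the columns of
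$G_2(\cdot,y)$ lie in the closed span of the $\phi_j$ in $L^2(B_{1/2})$, and
$K=G_2$ for $x\in B_{1/2}$. For fixed $y$, the section of $O_a^+$ is a ball that
contains $B_{1/2}$ and does not contain $y$. Unique continuation in this ball
gives $K=G_1$ if $y\in U^-$. Unique continuation in its intersection with $U^-$,
where $L_1=L_2$, gives $K=G_2$ if $x\in U^-$. \qed

\begin{lemma}\label{L4.3}
Let $0<\e<1$ and $\omega=\{|(x_1,\dots,x_{n-1})|<1/8,\ |x_n|<d\}$. For all small
$d$ there is a linear map $T$, from solutions of $L_2u=0$ in $U$ to solutions of
$L_1u=0$ in $\omega$, such that $Tu=u$ in $\omega\setminus\mathcal B$ and
\begin{equation}\label{4.5}
|Tu(x)|+|\nabla Tu(x)|\leq C\|u\|_{L^2(|y-x|<\e d)},\qquad x\in\omega .
\end{equation}
The constant does not depend on $u$ or $x$.
\end{lemma}

\pf Let $S=\{(x,y):x\in\overline\omega,\ \e d/4\leq|x-y|\leq\e d\}$, and let
$\hat x$ be the projection of $x$ to $\Sigma$. If $|y-a|=|x-a|$ for all
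$a\in\Sigma$ with $|a-\hat x|\leq d$, then $y$ is $x$ or its mirror image in
$\Sigma$. Neither happens in $S$. By compactness and scaling there is
$\eta\in(0,1/10)$, independent of $d$, such that the open sets
$O_a^\pm\cap\{d<|x-a|<5d,\ |x-y|<d\}$ cover $S$.

The matrices $K_a^\pm$ agree on the overlaps of these sets. To see this, fix $x$
and let $Q=\{|y-\hat x|<12d\}$. If $d<|x-a|<5d$, the section of $O_a^-$ over $x$
is a ball in $Q$ centered at $a$. The section of $O_a^+$ meets $Q$ in the
complement of a closed ball, which is centered at $a$, lies in $Q$ and contains
$x$. The intersection of two sets of these kinds is connected and symmetric about
$\Sigma$. If it is not empty, it therefore meets $\Sigma\cap Q\subset U^-$. In
$U^-$ both matrices equal $G_1$, and unique continuation in $y$ applies.

We get one smooth $K$ near $S$ satisfying (\ref{4.3}). Define
\[
Tu(x)=\int K(x,y)\,L_2(\chi u)(y)\,dy ,
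\]
where $\chi\in C_0^\infty(|y-x|<\e d)$ equals $1$ near the ball
$|y-x|\leq\e d/4$. The integral does not depend on $\chi$, because
$L_{2,y}^tK=0$. Keeping $\chi$ fixed as $x$ varies slightly, we find $L_1Tu=0$.
Since $L_2(\chi u)=[L_2,\chi]u$, an integration by parts gives (\ref{4.5}). If
$x_n<0$, then $K=G_2$ and $Tu(x)=u(x)$. By unique continuation this persists in
the connected set $\omega\setminus\mathcal B$, where $L_1=L_2$. \qed

\section{Local gauge equivalence.}

We shall show that near $0$ the operator $T$ acts as a multiplication on a
sufficiently large family of solutions. Let $H_l$ be the space of $\C^m$-valued
harmonic polynomials homogeneous of degree $l$, with the norm $|h|$ of
$L^2(S^{n-1})$.

\begin{lemma}\label{L5.1}
For $z\in U$, $l\geq0$ and $h\in H_l$ there is a unique solution $u_{z,h}$ of
$L_2u=0$ in $\R^n$ such that $u_{z,h}(z+y)-h(y)\in X_{l+1/2}$. It is smooth in
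$(z,x)$, and
\begin{equation}\label{5.1}
u_{z,h}(z+y)=h(y)+O(|y|^{l+1}),\qquad
\|u_{z,h}\|_{L^2(|x-z|<r)}\leq Cr^l|h|\quad(r\leq1).
\end{equation}
For $l\geq1$ there are linear maps $E_j(z):H_l\to H_l$ such that
\begin{equation}\label{5.2}
\partial_{z_j}u_{z,h}=-u_{z,\partial_jh}-u_{z,E_j(z)h},\qquad
\|E_j\|+\|\nabla_zE_j\|\leq C .
\end{equation}
The constants $C$ do not depend on $l$ or $z$.
\end{lemma}

\pf Let $P_z$ be the operator $P_2$ written in the variable $y=x-z$. Let $S_l$ be
the inverse of $\Delta$ on $X_{l+1/2}$. Let $Y_l$ be the space of functions
supported in $|y|\leq2$, with the norm $\|\cdot\|_{l-3/2}$. The inclusion
$Y_l\subset Y_{l-1}$ has norm at most $2$. Let $Q$ be any first order operator
with coefficients supported in $|y|\leq2$ and bounded by $\delta_0$. Then
(\ref{4.1}) and a direct integration give
\begin{equation}\label{5.3}
\|QS_l\|_{Y_l\to Y_l}+\|QS_{l-1}\|_{Y_l\to Y_l}\leq C\delta_0,\qquad
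\|Qh\|_{Y_l}\leq C(l+1)|h| .
\end{equation}
This applies to $P_z$ and to its first and second derivatives in $z$. Put
\[
J_zh=h-S_l(I+P_zS_l)^{-1}P_zh,\qquad u_{z,h}(x)=(J_zh)(x-z).
\]
Then $(\Delta+P_z)J_zh=0$ for $y\neq0$, and $\|J_zh-h\|_{l+1/2}\leq C|h|$ by
(\ref{4.1}). Since $J_zh\in H^1_{loc}$ and $n\geq2$, the equation holds across
$y=0$. Smoothness follows from the formula and elliptic regularity. A smooth
function with finite norm $\|\cdot\|_{l+1/2}$ is $O(|y|^{l+1})$, so we have
(\ref{5.1}). Uniqueness follows from (\ref{4.2}).

Let $l\geq1$ and $\pi_l=S_{l-1}-S_l$. For $\varphi\in Y_l$ the function
$\pi_l\varphi$ is harmonic in $\R^n\setminus\{0\}$. Its norm
$\|\cdot\|_{l-1/2}$ over $|y|<1$ and its norm $\|\cdot\|_{l+1/2}$ over $|y|>1$ are
finite. Expansion in spherical harmonics shows that $\pi_l\varphi\in H_l$.
Integrating over $1<|y|<2$ and using (\ref{4.1}), we get
\begin{equation}\label{5.4}
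|\pi_l\varphi|\leq Cl^{-1}\|\varphi\|_{Y_l}.
\end{equation}
The functions $w'=\partial_{y_j}J_zh-J_z\partial_jh$ and
$w''=\partial_{z_j}J_zh$ both solve $(\Delta+P_z)w=F$, where
$F=-(\partial_{z_j}P_z)J_zh\in Y_l$. We have $w''\in X_{l+1/2}$ and, by
(\ref{4.1}), $w'\in X_{l-1/2}$. Thus $w'=S_{l-1}\varphi$ with
$\varphi=(I+P_zS_{l-1})^{-1}F\in Y_l$. Now $w'-w''$ solves the homogeneous
equation, and $w'-w''-\pi_l\varphi=S_l\varphi-w''\in X_{l+1/2}$. By uniqueness
$w'-w''=J_z\pi_l\varphi$. This is the identity in (\ref{5.2}), with
\[
E_j(z)h=-\pi_l(I+P_zS_{l-1})^{-1}(\partial_{z_j}P_z)J_zh .
\]
The bounds follow from this formula and its derivative in $z$, since the factor
$l^{-1}$ in (\ref{5.4}) cancels the factor $l+1$ in (\ref{5.3}). \qed

\medskip
Let $\mathcal Z=\{\zeta\in\C^n:\zeta\cdot\zeta=0,\ \sum|\zeta_j|^2=1\}$, with its
$O(n)$-invariant probability measure. The dot product is bilinear. Let
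$\cH_l\subset L^2(\mathcal Z)$ consist of the restrictions of the homogeneous
polynomials of degree $l$ in $\zeta$. Each such polynomial is a harmonic one plus
a multiple of $\zeta\cdot\zeta$. The scalar harmonic polynomials of degree $l$
form an irreducible $O(n)$-module, so restriction identifies them with $\cH_l$.
For functions of $\zeta$, scalar or not, $|\cdot|$ now denotes the norm of
$L^2(\mathcal Z)$.

For $\zeta\in\mathcal Z$ the polynomial $(\zeta\cdot y)^l$ is harmonic in $y$. To
a linear functional on scalar harmonic polynomials of degree $l$ assign its value
on $(\zeta\cdot y)^l$, as a function of $\zeta$. By Schur's lemma this is a
nonzero multiple of an isometry onto $\cH_l$. In this way the linear map
$H_l\ni h\mapsto(Tu_{z,h})(x)\in\C^m$ corresponds to an $m\times m$ matrix
$\Phi_l(x,z)$ with entries in $\cH_l$, smooth in $(x,z)$. Composition with
$E_j(z)$ corresponds to an operator $E_j'(z)$ on such matrices, with the same
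bounds as in (\ref{5.2}). We define the \emph{moments} of $T$ by
\[
M_l(x)=\Phi_l(x,x),\qquad x\in\omega .
\]
By (\ref{5.1}) and Lemma \ref{L4.3}, in $\omega\setminus\mathcal B$ we have
$M_0=I_m$ and $M_l=0$ for $l\geq1$.

Put $(\mathcal R_j\Phi)_l=l\zeta_j\Phi_{l-1}+E_j'\Phi_l$. By (\ref{5.2}),
$(\partial_{z_j}+\mathcal R_j(z))\Phi=0$ in the components $l\geq1$, and the same
holds for the $x$-derivatives of $\Phi$. Therefore
\[
(\partial_j+\mathcal R_j)M=\partial_{x_j}\Phi|_{z=x}\quad(l\geq1),\qquad
(\partial_j+\mathcal R_j)^2M=\partial_{x_j}^2\Phi|_{z=x}\quad(l\geq2).
\]
Insert this in $L_{1,x}\Phi=0$ and take the component $l+1$. The term containing
$M_{l-1}$ has the factor $\zeta\cdot\zeta=0$. Writing
\[
F_l(M)=\Delta M_{l+1}+2(l+1)\,\zeta\cdot\nabla M_l ,
\]
we obtain
\begin{equation}\label{5.5}
|F_l(M)|\leq C_*\big(|\nabla M_{l+1}|+|M_{l+1}|+l|M_l|\big),\qquad l\geq1,
\end{equation}
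with $C_*$ independent of $l$, $\e$ and $d$. Moreover (\ref{4.5}), (\ref{5.1}) and
(\ref{5.2}) give $|M_l|+|\nabla M_l|\leq C(\e,d)\,(2\e d)^l$ in $\omega$.

\begin{lemma}\label{L5.2}
There is $\e_0=\e_0(n)\in(0,1)$ with the following property. Let $M_l$, $l\geq1$,
be smooth matrix functions in $\{x_n<1\}$ with entries in $\cH_l$, all vanishing
outside one bounded subset of $\{x_n\geq0\}$. Suppose that (\ref{5.5}) holds with
$C_*=1$ and that $\|M_l\|_{H^1(x_n<1)}\leq C_0\e_0^l$ for some $C_0$. Then all
$M_l$ vanish for $x_n<1/2$.
\end{lemma}

We postpone the proof to \S6 and finish the proof of Theorem \ref{T2}. Take
$\e=\e_0/2$. Take $d$ so small that Lemma \ref{L4.3} holds, $C_*d\leq1$, and
$\mathcal B$ does not meet the lateral boundary of $\omega$. Extend $M_l$,
$l\geq1$, by zero to $\{x_n<d\}$. The functions $d^{-l}M_l(dx)$ satisfy
(\ref{5.5}) with $C_*d$ in place of $C_*$, so Lemma \ref{L5.2} applies to them.
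In particular $M_1=0$ in the ball $U'=\{|x|<d/2\}$. Put $g=M_0$.

Let $u=u_{z,h}$ with $z\in U'$ and $h\in H_0$ or $h\in H_1$, and let $x\in U'$.
By (\ref{5.1}) we can choose $h_1\in H_1$ so that, with $h_0=u(x)$, the solution
$u-u_{x,h_0}-u_{x,h_1}$ vanishes at $x$ together with its gradient. This solution
belongs to the space $X_{3/2}$ centered at $x$, since the condition at infinity
does not depend on the center. By (\ref{4.2}) it is zero. As $M_1(x)=0$, we get
\[
Tu(x)=(Tu_{x,h_0})(x)+(Tu_{x,h_1})(x)=g(x)u(x).
\]
Hence the first order operator $L_1g-gL_2$ annihilates $u$ in $U'$. Linear
combinations of these $u$ have arbitrary value and gradient at $z$, so
$L_1g=gL_2$ in $U'$. Finally, $g=I_m$ in $U'\setminus\mathcal B$. Thus $g(0)=I_m$
and $g$ is nonsingular in a smaller ball. \qed

\section{Unique continuation for the moments.}

This section contains the proof of Lemma \ref{L5.2}. The constants $c,C$ depend
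only on $n$. Let $\Pi_l$ be the orthogonal projection of $L^2(\mathcal Z)$ onto
$\cH_l$.

\begin{lemma}\label{L6.1}
If $l\geq2$ and $w=(w_1,\dots,w_n)$ with $w_j\in\cH_l$, then
\[
|w|^2\leq C\big(l\,|(1-\Pi_{l-1})\bar\zeta\cdot w|^2+|\bar\zeta\cdot w|^2+|\zeta\cdot w|^2\big).
\]
\end{lemma}

\pf Let $a_j:\cH_l\to\cH_{l+1}$ be multiplication by $\zeta_j$, so that
$a_j^*=\Pi_l\bar\zeta_j$. Let $\partial_j$ act on harmonic representatives. In the
Fischer inner product $p(\partial)\bar q(0)$ the adjoint of $a_j$ is
$\partial_j$. By Schur's lemma this product is proportional to that of
$L^2(\mathcal Z)$ on each $\cH_l$. Hence $\partial_j=\nu_la_j^*$ on $\cH_{l+1}$
for some $\nu_l>0$. If $p$ is harmonic of degree $l\geq1$, the harmonic
representative of $a_jp$ is $\zeta_jp-(\zeta\cdot\zeta)\partial_jp/(2l+n-2)$.
Differentiating it we get, on $\cH_l$,
\begin{equation}\label{6.1}
\nu_la_i^*a_j=\delta_{ij}+\nu_{l-1}a_ja_i^*-\theta a_ia_j^*,\qquad
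\theta=\frac{2\nu_{l-1}}{2l+n-2}.
\end{equation}
Sum over $i=j$, and use $\sum a_j^*a_j=1$ and Euler's identity. This gives
$\nu_l=l+n-2l/(2l+n-2)$. So $l+n-1\leq\nu_l\leq l+n$, and $0<\theta\leq2$ for
$l\geq2$.

Put $\alpha=|\Pi_{l-1}\bar\zeta\cdot w|^2$ and
$\beta=\sum_{i,j}(a_j^*w_i,a_i^*w_j)$. We have
$|\bar\zeta\cdot w|^2=\sum(a_i^*a_jw_i,w_j)$ and
$|\zeta\cdot w|^2=\sum(a_i^*a_jw_j,w_i)$. So (\ref{6.1}) gives
\[
\nu_l|\bar\zeta\cdot w|^2=|w|^2+\nu_{l-1}\alpha-\theta\beta,\qquad
\nu_l|\zeta\cdot w|^2=|w|^2+\nu_{l-1}\beta-\theta\alpha .
\]
The second identity implies $\beta\leq C(|\zeta\cdot w|^2+\alpha)$. The first
reads
\[
|w|^2=\nu_l|(1-\Pi_{l-1})\bar\zeta\cdot w|^2+(\nu_l-\nu_{l-1})\alpha+\theta\beta .
\]
Since $\alpha\leq|\bar\zeta\cdot w|^2$, the lemma follows. \qed

\medskip
Write $t=x_n$ and $\phi(t)=(2-t)^2/2$. We use the weights
$\psi=\lambda\phi(t)+\mbox{const}$, $\lambda\geq1$. On $[0,1]$ they satisfy
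$\lambda\leq-\psi'\leq2\lambda$ and $\psi''=\lambda$. Let $\|\cdot\|$ be the norm
of $L^2(\R^n\times\mathcal Z)$, and put
$\|v\|_{(l)}^2=\|\nabla v\|^2+l^2\lambda^2\|v\|^2$. Introduce
\[
\nabla_l=\nabla-l\psi'e_n,\quad \nabla_l^*=-\nabla-l\psi'e_n,\quad
\Delta_l=\nabla_l\cdot\nabla_l,\quad D_l=\zeta\cdot\nabla_l,\quad
D_l^*=\bar\zeta\cdot\nabla_l^* ,
\]
where $e_n=(0,\dots,0,1)$. The components of $\nabla_l^*$ and $\nabla_l$ commute,
except that $[\nabla^*_{l,n},\nabla_{l,n}]=2l\lambda$. So for smooth $v$ with
compact support in $x$
\begin{equation}\label{6.2}
\|D_lv\|^2=\|D_l^*v\|^2+2l\lambda\|\zeta_nv\|^2 .
\end{equation}

\begin{lemma}\label{L6.2}
There are $\delta\in(0,1)$ and $l_0\geq2$, depending only on $n$, with the
following property. Let $t_*\leq1$ and $e^{-\psi}\leq\delta\lambda^{-2}$ on
$[0,t_*]$. Let $N_l\in C_0^\infty(\R^n)$ be matrices with entries in $\cH_l$,
supported in $0\leq t\leq t_*$, with $N_l=0$ for $l<l_0$. Suppose that
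\begin{equation}\label{6.3}
|F_l(N)|\leq|\nabla N_{l+1}|+|N_{l+1}|+l|N_l|+R_l(x),\qquad l\geq l_0-1,
\end{equation}
\begin{equation}\label{6.4}
\limsup_{l\to\infty}\|e^{l\psi}N_l\|_{(l)}^{1/l}<2 .
\end{equation}
Then
\begin{equation}\label{6.5}
\sum_l\|e^{l\psi}N_l\|_{(l)}^2\leq C\lambda\sum_{l\geq l_0-1}\|e^{l\psi}R_l\|^2 .
\end{equation}
\end{lemma}

\pf The left side of (\ref{6.5}) is not known to be finite, so we damp the large
$l$. For an integer $q\geq1$ put
\[
\beta_l=\max\Big(\tfrac12,\ \min\big(1,\sqrt{q/(l+1)}\,\big)\Big),\quad
\kappa_l=\beta_0\cdots\beta_{l-1},\quad r_l=2(l+1)\beta_l .
\]
The sequence $r_l^2/(l+1)$ is nondecreasing. Hence
\begin{equation}\label{6.6}
l\leq r_{l-1}\leq2l,\qquad r_l^2-r_{l-1}^2\geq l .
\end{equation}
With $\rho=e^{-\psi}$ and $v_l=\kappa_le^{l\psi}N_l$ we have
\[
\mathcal P_l:=\kappa_{l+1}e^{l\psi}F_l(N)=\rho\Delta_{l+1}v_{l+1}+r_lD_lv_l .
\]
We first prove, for sequences with finitely many nonzero terms and without using
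(\ref{6.3}), that
\begin{equation}\label{6.7}
\sum l\|v_l\|_{(l)}^2\leq C\lambda\sum\|\mathcal P_l\|^2 .
\end{equation}
Put $\mathcal Q_l=\rho\Delta_l^*v_l+r_l\Pi_lD_{l+1}^*v_{l+1}$. Expanding the
squares and shifting the index, we find
\[
\sum\|\mathcal P_l\|^2\geq\sum\big(\|\mathcal P_l\|^2-\|\mathcal Q_l\|^2\big)
=\sum(I_l+I_l'+I_l''),
\]
where
\begin{align*}
I_l&=r_l^2\|D_lv_l\|^2-r_{l-1}^2\|\Pi_{l-1}D_l^*v_l\|^2,\\
I_l'&=\|\rho\Delta_lv_l\|^2-\|\rho\Delta_l^*v_l\|^2,\\
I_l''&=2r_l\,\mathrm{Re}\big[(\rho\Delta_{l+1}v_{l+1},D_lv_l)-(D_{l+1}^*v_{l+1},\rho\Delta_l^*v_l)\big].
\end{align*}
In $I_l''$ we dropped $\Pi_l$, because $\rho\Delta_l^*v_l$ has entries in
$\cH_l$. Write $v=v_l$ and $\rho_*=\delta\lambda^{-2}$.

\emph{The term $I_l$.} By (\ref{6.2}) and (\ref{6.6}),
\[
I_l\geq l\|D_lv\|^2+l^2\|(1-\Pi_{l-1})D_l^*v\|^2+2l^3\lambda\|\zeta_nv\|^2 .
\]
Apply Lemma \ref{L6.1} to $w=\nabla_l^*v$. Here $\bar\zeta\cdot w=D_l^*v$, whose
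norm is at most $\|D_lv\|$, and $\zeta\cdot w=-D_lv-2l\psi'\zeta_nv$. This gives
$l\|\nabla_l^*v\|^2\leq C\lambda I_l$. Also, for $l\geq2$,
\[
\|\nabla_l^*v\|^2=\|\nabla v\|^2+l^2\|\psi'v\|^2-l\lambda\|v\|^2\geq\tfrac12\|v\|_{(l)}^2 .
\]
Thus $I_l\geq c\lambda^{-1}l\|v\|_{(l)}^2$.

\emph{The term $I_l'$.} With $\xi=l\psi'$, the operators $\Delta_l$ and
$\Delta_l^*$ equal $\Delta+\xi^2\mp(2\xi\partial_t+\xi')$. Integration by parts
gives
\begin{align*}
-\tfrac14I_l'={}&\int(\rho^2\xi)'\big(|\nabla v|^2-2|\partial_tv|^2\big)dx
-\int\rho^2\xi'|\nabla v|^2dx\\
&+\int\big(\tfrac12(\rho^2\xi')''+\rho^2\xi^2\xi'-(\rho^2\xi^3)'\big)|v|^2dx .
\end{align*}
Since $|\xi|\leq2l\lambda$, $\xi'=l\lambda$ and $\rho'=-\psi'\rho$, we get
$|I_l'|\leq C\rho_*^2\lambda^2l\|v\|_{(l)}^2$.

\emph{The term $I_l''$.} We have
\[
\rho\Delta_{l+1}=\Delta_l\rho,\qquad
\rho D_{l+1}^*=(D_l^*-2\bar\zeta_n\psi')\rho,\qquad
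[D_l^*,\Delta_l]=4l\lambda\bar\zeta_n\nabla_{l,n}.
\]
So the third order terms cancel, and the bracket in $I_l''$ equals
\[
4l\lambda\big(\bar\zeta_n\nabla_{l,n}(\rho v_{l+1}),v_l\big)
+2\big(\bar\zeta_n\nabla_l(\psi'\rho v_{l+1}),\nabla_l^*v_l\big).
\]
Hence $|I_l''|\leq C\rho_*\lambda l\|v_{l+1}\|_{(l+1)}\|v_l\|_{(l)}$.

Since $\rho_*^2\lambda^2+\rho_*\lambda\leq2\delta\lambda^{-1}$, these three
estimates prove (\ref{6.7}) for small $\delta$. The constant does not depend on
$q$.

Now take the sequence in the lemma. We have $\kappa_l\leq C(q)2^{-l}$, so by
(\ref{6.4}) the norms $\|v_l\|_{(l)}$ decay exponentially. Apply (\ref{6.7}) to
the sequence truncated after the index $l'$. This leaves $\mathcal P_l$ unchanged
for $l<l'$. It replaces $\mathcal P_{l'}$ by $r_{l'}D_{l'}v_{l'}$, which tends to
$0$ as $l'\to\infty$. So (\ref{6.7}) holds for the full sequence, and its left
side is finite. By (\ref{6.3}),
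\[
\|\mathcal P_l\|\leq C\lambda^{-1}\big(\|v_{l+1}\|_{(l+1)}+\|v_l\|_{(l)}\big)+\|e^{l\psi}R_l\| .
\]
If $l_0$ is large, the factor $l$ on the left of (\ref{6.7}) absorbs the first
two terms. Finally, $\kappa_l=1$ for $l\leq q$, and we get (\ref{6.5}) by letting
$q\to\infty$. \qed

\medskip
\noindent\underline{Proof of Lemma \ref{L5.2}.} For $j\geq0$ put
\[
\lambda_j=40\cdot2^j,\qquad \e_j=e^{-3}\delta\lambda_j^{-2},\qquad
t_0=1,\quad t_{j+1}=t_j-5/\lambda_j .
\]
This defines $\e_0$, and all $t_j>3/4$. Below, $C'$ denotes constants that may
depend on the sequence $M$ but not on $j$ or $l$. We prove by induction on $j$
that
\begin{equation}\label{6.8}
\|M_l\|_{H^1(t<t_j)}\leq C_j\e_j^l,\qquad l\geq l_0,
\end{equation}
keeping track of $C_j$. For $j=0$ this is the hypothesis.

Assume (\ref{6.8}). Choose a cutoff $0\leq\chi(t)\leq1$, equal to $1$ for
$t\leq t_j-1/\lambda_j$ and supported in $t<t_j$, with
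$|\chi'|+|\chi''|\leq C\lambda_j^2$. Put $N_l=\chi M_l$ for $l\geq l_0$, and
$N_l=0$ for $l<l_0$. For $l\geq l_0$ the inequality (\ref{6.3}) holds with $R_l$
supported in the layer $t_j-1/\lambda_j\leq t\leq t_j$ and
$\|R_l\|\leq C\lambda_j^2\,l\,C_j\e_j^l$. For $l=l_0-1$ we take
$R_l=|\Delta N_{l_0}|$. Its norm is at most $C'\lambda_j^2$, since
$\Delta M_{l_0}\in L^2(t<1)$ by (\ref{5.5}).

Consider the weights
\[
\psi_\lambda=\lambda\big(\phi(t)-\phi(t_j)\big)-\log\e_j-3,\qquad1\leq\lambda\leq\lambda_j .
\]
On $[0,t_j]$ we have $0\leq\phi(t)-\phi(t_j)\leq3/2$, and hence
$e^{-\psi_\lambda}\leq\delta\lambda^{-2}$. In the layer,
$\e_je^{\psi_\lambda}\leq e^{-1}$. Therefore
\begin{equation}\label{6.9}
\Big(\sum_{l\geq l_0-1}\|e^{l\psi_\lambda}R_l\|^2\Big)^{1/2}
\leq C'\lambda_j^2\big(C_j+e^{2l_0\lambda_j}\big).
\end{equation}
Condition (\ref{6.4}) holds for $\lambda=1$ by (\ref{6.8}), because
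$\e_je^{\psi_1}<1$. Suppose it holds for some $\lambda$. Then (\ref{6.5}) and
(\ref{6.9}) show that the upper limit in (\ref{6.4}) is at most $1$. If $\lambda$
is increased by at most $1/4$, this upper limit is at most $e^{3/8}<2$. After
finitely many steps we reach $\psi=\psi_{\lambda_j}$, and (\ref{6.5}) gives
\begin{equation}\label{6.10}
\big\|e^{l\psi}(|M_l|+|\nabla M_l|)\big\|_{L^2(t<t_{j+1})}\leq
C_{j+1}:=C'\lambda_j^3\big(C_j+e^{2l_0\lambda_j}\big),\qquad l\geq l_0 .
\end{equation}
For $t\leq t_{j+1}$ we have $e^{-\psi}\leq e^{-2}\e_j\leq\e_{j+1}$. This
completes the induction.

The numbers $K_j=C_je^{-3l_0\lambda_j}$ satisfy
$K_{j+1}\leq C'\lambda_j^3e^{-3l_0\lambda_j}(K_j+1)$, so they are bounded. Thus
$C_{j+1}\leq C'e^{6l_0\lambda_j}$. For $t\leq1/2$ we have
$\psi_{\lambda_j}\geq\lambda_j/4$, and (\ref{6.10}) yields
\[
\|M_l\|_{L^2(t<1/2)}\leq C'e^{(6l_0-l/4)\lambda_j}.
\]
Letting $j\to\infty$, we find that $M_l=0$ in $t<1/2$ for all $l>24l_0$.

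The remaining moments are removed by downward induction. Let $l\geq1$ and
$M_{l+1}=0$ in $t<1/2$. Then $|\zeta\cdot\nabla M_l|\leq|M_l|$ there, by
(\ref{5.5}). Multiplication by $\zeta_n$ is injective on the finite-dimensional
space $\cH_l$, since $\zeta_n\neq0$ on a dense subset of $\mathcal Z$. So
(\ref{6.2}) gives, with some $c_l>0$,
\[
c_l\lambda\|e^{l\lambda\phi}N\|^2\leq\|e^{l\lambda\phi}\zeta\cdot\nabla N\|^2
\]
for $N\in C_0^\infty(\R^n)$ with entries in $\cH_l$. Take $N=\chi(t)M_l$, where
$\chi$ is supported in $t<1/2$ and equals $1$ for $t\leq t'<1/2$. For large
$\lambda$ the term $\chi\,\zeta\cdot\nabla M_l$ is absorbed by the left side.
Since $\phi$ decreases, we get
$c_l\lambda\|M_l\|^2_{L^2(t<t')}\leq C\|\chi'M_l\|^2$. Letting
$\lambda\to\infty$ and then $t'\to1/2$, we obtain $M_l=0$ in $t<1/2$. This proves
Lemma \ref{L5.2}, and with it Theorems \ref{T2} and \ref{T1}. \qed

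\begin{thebibliography}{DKSU1}
\bibitem[AB]{AB} Y. Aharonov, D. Bohm, Significance of electromagnetic potentials
in the quantum theory, Phys. Rev. 115 (1959).
\bibitem[AGTU]{AGTU} P. Albin, C. Guillarmou, L. Tzou, G. Uhlmann, Inverse
boundary problems for systems in two dimensions, Ann. Henri Poincar\'e 14 (2013).
\bibitem[Ar]{Ar} N. Aronszajn, A unique continuation theorem for solutions of
elliptic partial differential equations or inequalities of second order, J. Math.
Pures Appl. 36 (1957).
\bibitem[B]{B} L. Bers, Theory of pseudo-analytic functions, New York University,
1953.
\bibitem[C1]{C1} M. Ceki\'c, Calder\'on problem for Yang-Mills connections,
arXiv:1704.01362.
\bibitem[C2]{C2} M. Ceki\'c, Calder\'on problem for systems via complex parallel
transport, arXiv:2309.09348.
\bibitem[CJLT]{CJLT} L. Chen, Y. Jiang, H. Liu, L. Tao, Determining Schr\"odinger
potentials on Riemannian manifolds, arXiv:2609.18711.
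\bibitem[DKSU]{DKSU} D. Dos Santos Ferreira, C. Kenig, J. Sj\"ostrand, G. Uhlmann,
Determining a magnetic Schr\"odinger operator from partial Cauchy data, Comm.
Math. Phys. 271 (2007).
\bibitem[DKSU1]{DKSU1} D. Dos Santos Ferreira, C. Kenig, J. Sj\"ostrand,
G. Uhlmann, On the linearized local Calder\'on problem, Math. Res. Lett. 16 (2009).
\bibitem[E]{E} G. Eskin, Global uniqueness in the inverse scattering problem for
the Schr\"odinger operator with external Yang-Mills potentials, Comm. Math. Phys.
222 (2001).
\bibitem[E1]{E1} G. Eskin, Inverse problems for Schr\"odinger equations with
Yang-Mills potentials in domains with obstacles and the Aharonov-Bohm effect,
arXiv:math/0505554.
\bibitem[I]{I} V. Isakov, On uniqueness in the inverse conductivity problem with
local data, Inverse Probl. Imaging 1 (2007).
\bibitem[IY]{IY} O. Imanuvilov, M. Yamamoto, Remark on Calder\'on's problem for
the system of elliptic equations, arXiv:1503.06494.
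\bibitem[KOP]{KOP} Y. Kurylev, L. Oksanen, G. Paternain, Inverse problems for the
connection Laplacian, arXiv:1509.02645.
\bibitem[KSU]{KSU} C. Kenig, J. Sj\"ostrand, G. Uhlmann, The Calder\'on problem
with partial data, Ann. of Math. 165 (2007).
\bibitem[LaU]{LaU} M. Lassas, G. Uhlmann, On determining a Riemannian manifold
from the Dirichlet-to-Neumann map, Ann. Sci. \'Ecole Norm. Sup. 34 (2001).
\bibitem[LeU]{LeU} J. Lee, G. Uhlmann, Determining anisotropic real-analytic
conductivities by boundary measurements, Comm. Pure Appl. Math. 42 (1989).
\bibitem[LLO]{LLO} T. Liimatainen, Y.-H. Lin, P. Ola, A Schiffer-type inverse
obstacle problem for the planar Schr\"odinger equation with a single measurement,
arXiv:2610.12206.
\bibitem[O1]{O1} OpenAI, Smooth anisotropic uniqueness in the Calder\'on problem
from one boundary patch, preprint, September 24, 2026, github.com/openai/math.
\bibitem[O2]{O2} OpenAI, Determination of a metric and a unitary connection from
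one boundary patch, preprint, October 5, 2026, github.com/openai/math.
\bibitem[PS]{PS} G. Paternain, M. Salo, Carleman estimates for geodesic X-ray
transforms, Ann. Sci. \'Ecole Norm. Sup. 56 (2023).
\bibitem[WY]{WY} T. T. Wu, C. N. Yang, Concept of nonintegrable phase factors and
global formulation of gauge fields, Phys. Rev. D 12 (1975).
\bibitem[Z]{Z} A. Zeriahi, Bases communes dans certains espaces de fonctions
harmoniques et fonctions s\'epar\'ement harmoniques sur certains ensembles de
$\C^n$, Ann. Fac. Sci. Toulouse Math. 4 (1982).
\end{thebibliography}

\end{document}
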